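\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\epsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\title[A short proof of ill-posedness for Euler]
{A short proof of strong ill-posedness for the incompressible Euler equation in borderline spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bourgain and Li proved that in dimensions $d=2,3$ a smooth Euler flow can be made to leave
$W^{d/p+1,p}$, or $B^{d/p+1}_{p,q}$ with $q>1$, instantaneously by an arbitrarily small change of its
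initial velocity in that space. We give one short proof that covers both dimensions, all of these
spaces, and both compactly supported and $C^\infty$ perturbations. Weak pairs of plane waves are
inserted, one at a time, around a single fluid particle. Each insertion is controlled by a standard
energy estimate, and their combined effect by a $2\times2$ system with nonnegative coefficients.
The proof uses no symmetry, works for every $d\ge2$, and gives an infinite norm at every positive
time of the interval considered.
\end{abstract}
\maketitle

\section{Introduction}
The velocity $u$ and pressure $\mathsf p$ of an ideal fluid filling $\R^d$, $d\ge 2$, satisfy
\begin{align}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla\mathsf p=0,\qquad \dv u=0.
\end{align}
To treat all dimensions together, we write $(Du)_{ij}=\partial_ju_i$ and regard the vorticity as the
antisymmetric matrix $\omega=\curl u:=Du-(Du)^T$. It determines the velocity by the Biot--Savart law
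$u=\cK\omega:=\Delta^{-1}\dv\omega$, and it solves
\begin{align}\label{vort}
\partial_t\omega+u\cdot\nabla\omega+\omega\,Du+(Du)^T\omega=0.
\end{align}
In particular, the volume-preserving flow $\phi(t,x)$ of $u$ transports the zero set and the support
of $\omega$.

Local well-posedness of \eqref{euler} is classical in spaces that control $\|Du\|_\infty$. See Kato
\cite{Kato} and Kato--Ponce \cite{KP} for Sobolev spaces of order greater than $d/p+1$, and Vishik
\cite{Vishik} and Chae \cite{Chae} for $B^{d/p+1}_{p,1}$. The other spaces of order $d/p+1$ were
treated by Bourgain and Li \cite{BL} (see also \cite{BL3}). In outline their result reads as follows.
\medskip

\noindent\textbf{Theorem} (Bourgain--Li). For $d=2,3$, $1<p<\infty$ and $1<q\le\infty$, equation
\eqref{euler} is strongly ill-posed, near any smooth datum, in $W^{d/p+1,p}$ and in $B^{d/p+1}_{p,q}$.
\medskip

The proof in \cite{BL} is built on odd flows for $d=2$ and on axisymmetric flows for $d=3$, with
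separate perturbation and gluing arguments for the different cases. The simplest later proofs known
to us are the following two. Elgindi and Jeong \cite{EJ} treat Sobolev spaces on $\mathbb T^2$, using
small vorticities that are odd in both variables. Kim and Jeong \cite{KJ} treat $H^{d/2+1}(\R^d)$,
$d\ge3$, using small axisymmetric data; they obtain nonexistence by contradiction, without
constructing a solution of bounded vorticity. Both proofs perturb the zero solution. Both follow the
vorticity at many scales at once, by means of a pointwise expansion of the Biot--Savart integral of
Kiselev--\v Sver\'ak type \cite{KS}. For recent results at the endpoint $p=\infty$ and in Lorentz
spaces, which we do not consider, see Shikh Khalil \cite{SK} and Bang--Cheskidov \cite{BC}.

Our aim is to prove the whole theorem by an argument that needs neither symmetry nor such an
expansion, and that handles only one scale at a time. We call a solution of \eqref{euler} on $[0,T]$
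\emph{regular} if it belongs to $C([0,T];H^m)$ for every $m$ and its vorticity is compactly supported.

\begin{thm}\label{main}
Let $d\ge2$, $1<p<\infty$, $1<q\le\infty$ and $\eps>0$. Let $\bar u$ be a regular solution on $[0,T]$,
with vorticity $\bar\omega$. There is a divergence-free field $w$ with the following properties.
\begin{enumerate}
\item $\|w\|_{B^{d/p+1}_{p,q}}+\|w\|_{W^{d/p+1,p}}+\|w\|_{L^2}+\|\curl w\|_{L^1}+\|\curl w\|_{L^\infty}<\eps$.
\item The datum $\bar u(0)+w$ has exactly one solution $u\in L^\infty([0,T];L^2)$ with bounded vorticity.
The vorticity $\omega$ is continuous, $\omega\in C([0,T];L^1\cap L^\infty)$, and
$u\in C([0,T];L^2\cap C^\theta)$ for all $0<\theta<1$.
\item For every $0<t\le T$,
\begin{align*}
\|\omega(t)\|_{\dot B^{d/p}_{p,\infty}}=+\infty,\qquad\text{and hence}\qquad
\|u(t)\|_{\dot B^{d/p+1}_{p,\infty}}=\|u(t)\|_{\dot W^{d/p+1,p}}=+\infty.
\end{align*}
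\end{enumerate}
In addition, either one of the following can be arranged.
\begin{enumerate}
\item[(4a)] \emph{(Non-compact case.)} The field $w$ and every $u(t)$ belong to $C^\infty(\R^d)$, and $u$
is a classical solution.
\item[(4b)] \emph{(Compact case.)} The field $w$ is supported in a prescribed open ball disjoint from
$\supp\bar\omega(0)$. There is a continuous curve $x_*(t)$ such that $u(t)$ is $C^\infty$ on
$\R^d\setminus\{x_*(t)\}$ for $0\le t\le T$.
\end{enumerate}
\end{thm}

\begin{rem}
Together with Remark \ref{local}, which localizes (3), this gives Theorems 1.2, 1.6, 1.8, 1.10, 1.12,
1.13 and 9.1--9.4 of the arXiv version of \cite{BL}. The given vorticity there is in $C_c^\infty$ and
has finite energy, so it generates a regular solution on some $[0,T]$. Any $T$ is allowed if $d=2$, or
if $d=3$ and the datum is axisymmetric without swirl \cite{MB}. For $d=2$ the perturbed solution extends
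to all times by Yudovich's theorem \cite{Yu}. The norm $\|w\|_{L^2}$ is equivalent to
$\|\curl w\|_{\dot H^{-1}}$. The velocity $\bar u(0)$ and its derivatives are $O(|x|^{-d})$, so
$\bar u(0)$ lies in all the spaces in (1). A smooth datum in $W^{d+1,p}$ whose vorticity is not
compactly supported can first be approximated by a divergence-free field in $C_c^\infty$.
\end{rem}

\begin{rem}
In \cite{BL} the compact case requires a symmetric background, and the conclusion is that the
essential supremum of the norm over each interval $(0,t_0]$ is infinite. Theorem \ref{main} is thus
somewhat stronger.
\end{rem}

We keep the three-step plan of \cite{BL}. In particular, two ideas are due to Bourgain and Li: spreading
the vorticity over many scales, and converting a large Lagrangian deformation into a large critical norm
by adding an oscillation. The simplification lies in how the steps are carried out.

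\begin{itemize}
\item[Step 1.] Large deformation. Follow a particle that carries no vorticity, and let $S(t)$ and $A(t)$
be the velocity gradient and the deformation matrix along its path. A disturbance of amplitude $\delta$
placed around it at a tiny scale sees only a linear flow. It changes $S(t)$ by
$\delta F(A(t))+O(\delta^2)$, where $F$ is explicit. Hence $N$ insertions with $\delta=\sigma/N$ form an
Euler polygon for the equation $\partial_\sigma S=F(A)$. Their cost in the critical norm is
$O(N^{1/q-1})$. For a suitable pair of plane waves this equation reduces to a positive $2\times2$ system,
and the deformation grows at least like $(\sigma t)^{1/3}$.
\item[Step 2.] Norm inflation. We insert one more wave packet, using the same lemma. The deformation
raises its frequency without reducing the size of its vorticity.
\item[Step 3.] Gluing. The first two steps apply to every regular solution, and they change its vorticity
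uniformly little on all of $[0,T]$. So we simply repeat them at a sequence of points.
\end{itemize}
Vortex stretching needs no separate treatment. The two waves have parallel vorticities, and the strain
they create does not stretch that direction; this is the first assertion in \eqref{model}.

Plane waves on a linear flow go back to Kelvin and to Craik and Criminale \cite{CC}. They were localized
along trajectories in \cite{FV,LH} and superposed iteratively in \cite{FH}. Adding layers at widely
separated scales is the method of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. Localized waves are added in
this way in the blow-up constructions of OpenAI (see the exposition \cite{Zheng}) and of Alp\"oge,
Buckmaster and Coiculescu \cite{ABC}. There each wave is strongly amplified by its predecessor, whereas
ours all stay weak. Our equation in the scale variable $\sigma$ is in the spirit of the leading-order models
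of \cite{Elgindi,SK}. No result of these papers is used below.

Section 2 fixes notation and lists the textbook facts that we use. Sections 3, 4 and 5 carry out the three
steps in order.

\section{Notation and preliminaries}
Throughout we fix $d,p,q,T$, the exponents
\begin{align*}
s=d/p\in(0,d),\qquad r\in(\max\{d,p\},\infty),
\end{align*}
and a function $\chi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$. All constants may depend on these
choices. For functions of $(t,x)$, the norm $\|\cdot\|_\infty$ is taken over $[0,T]\times\R^d$. Matrices
carry the operator norm. We put $\alpha\otimes\beta=\alpha\beta^T$ and
$\alpha\wedge\beta=\alpha\otimes\beta-\beta\otimes\alpha$, so that $|\alpha\wedge\beta|$ is the area of the
parallelogram spanned by $\alpha$ and $\beta$. The orthogonal projection onto the hyperplane normal to $k$
is $\Pi_k$. We write $\xi^\perp=(-\xi_2,\xi_1,0,\dots,0)$ and define $\nabla^\perp$ likewise. Finally
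$\QQ=\nabla\Delta^{-1}\dv$, $\PP=I-\QQ$, and $\Delta_hf=f(\cdot+h)-f$.

With $P_J$, $J\in2^{\mathbb Z}$, the Littlewood--Paley projections, $\|f\|_{\dot B^s_{p,q}}$ is the $\ell^q$
norm of the sequence $J^s\|P_Jf\|_p$, and $\|f\|_{B^s_{p,q}}=\|f\|_p+\|f\|_{\dot B^s_{p,q}}$. We use the
following standard facts \cite{BCD,MB,Triebel}.

\begin{itemize}
\item[(F1)] A divergence-free datum in $\bigcap_mH^m$ has a unique local solution that is continuous in time
with values in every $H^m$. It continues as long as $Du$ stays bounded. Two such solutions satisfy
$\|\tilde u(t)-u(t)\|_2\le e^{t\|Du\|_\infty}\|\tilde u(0)-u(0)\|_2$.
\item[(F2)] The operators $\partial_i\partial_j\Delta^{-1}$ are bounded on $L^r$. The space $W^{1,r}$ is an
algebra and embeds in $L^\infty$.
\item[(F3)] The supremum and the log-Lipschitz constant of $\cK\zeta$ are
$\lesssim\|\zeta\|_1+\|\zeta\|_\infty$. With constants depending on a bound for this quantity,
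$\|D\cK\zeta\|_\ell\lesssim\ell$ for $2\le\ell<\infty$, and
$\|D\cK\zeta\|_\infty\lesssim_m\log(e+\|\zeta\|_{H^m})$ for $m>d/2$.
\item[(F4)] $B^{s+1}_{p,\min\{p,2\}}\subset W^{s+1,p}$, and
$\|\curl u\|_{\dot B^s_{p,\infty}}\lesssim\|u\|_{\dot B^{s+1}_{p,\infty}}\lesssim\|u\|_{\dot W^{s+1,p}}$.
\end{itemize}
Apart from (F4), the critical spaces enter only through the next lemma.

\begin{lem}\label{besov}
If $g\in C_c^\infty$ and $\lambda_1,\dots,\lambda_N\ge1$ are distinct powers of $2$, then
\begin{align}\label{upper}
\Bigl\|\sum_{k=1}^N\lambda_k^{-1}g(\lambda_k\,\cdot)\Bigr\|_{B^{s+1}_{p,q}}\lesssim N^{1/q}\|g\|_{W^{d+1,p}}.
\end{align}
If $f\in L^p$ and $h\in\R^d$, then
\begin{align}\label{lower}
\|\Delta_h^df\|_p\lesssim|h|^s\|f\|_{\dot B^s_{p,\infty}}.
\end{align}
\end{lem}
\begin{proof}
By scaling and Bernstein's inequality,
\begin{align*}
J^{s+1}\|P_J(\lambda^{-1}g(\lambda\,\cdot))\|_p=(J/\lambda)^{s+1}\|P_{J/\lambda}g\|_p
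\lesssim\min\{(J/\lambda)^{s+1},(\lambda/J)^{d-s}\}\|g\|_{W^{d+1,p}}.
\end{align*}
Young's inequality for sequences bounds the homogeneous part of \eqref{upper}. The $L^p$ part is at most
$\sum\lambda_k^{-1-s}\|g\|_p\le2\|g\|_p$. For \eqref{lower}, sum over $J$ the bound
$\|\Delta_h^dP_Jf\|_p\lesssim\min\{1,(J|h|)^d\}J^{-s}\|f\|_{\dot B^s_{p,\infty}}$.
\end{proof}

Given a regular solution $u$ and a point $a$, we set
\begin{align*}
z(t)=\phi(t,a),\qquad S(t)=Du(t,z(t)),\qquad A(t)=D\phi(t,a).
\end{align*}
Thus $\partial_tA=SA$, $A(0)=I$ and $\det A=1$. With any invertible matrix $A$ we associate the vectors
\begin{align*}
\alpha=A^{-T}e_1,\qquad\beta=A^{-T}e_2.
\end{align*}
The objects belonging to $\tilde u$ or $u_k$ are written $\tilde z,\tilde S,\dots$ or $z_k,S_k,\dots$.
A regular solution $\tilde u$ is an \emph{$\eps$-perturbation of $u$ at $a$} if
$\tilde u(0)-u(0)\in C_c^\infty(B(a,\eps))$ and
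\begin{align*}
\|\tilde u(0)-u(0)\|_{B^{s+1}_{p,q}}+\|\tilde\omega-\omega\|_\infty
+\max_{[0,T]}\|\tilde u-u\|_2+\max_{[0,T]}|\tilde z-z|<\eps.
\end{align*}
Two successive $\eps/2$-perturbations at $a$ make an $\eps$-perturbation.

\section{Local construction of a large deformation}
For a divergence-free $g\in C_c^\infty(\R^d)$ and an invertible matrix $A$, define
\begin{align}\label{gA}
g_A=\PP\bigl(A^{-T}g(A^{-1}\cdot)\bigr),\qquad\text{so that}\qquad
\curl g_A(y)=A^{-T}(\curl g)(A^{-1}y)A^{-1}.
\end{align}
The first lemma says that a weak disturbance $g$, placed at a small scale, evolves into $g_{A(t)}$. It is
the only stability estimate that we need. Note that its constants depend on $u$ only through a bound
for $Du$.

\begin{lem}[Insertion]\label{insert}
For every $K>0$ there are $\gamma_0,C>0$ with the following property. Let $u$ be a regular solution with
$\|Du\|_\infty\le K$ and $\omega(0,a)=0$. Let $g\in C_c^\infty$ be divergence-free, with
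$0<\gamma:=\|g\|_{W^{3,r}}\le\gamma_0$. If $\lambda$ is large enough, depending on $u$ and $g$, then the
datum $u(0,x)+\lambda^{-1}g(\lambda(x-a))$ generates a regular solution $\tilde u$ on $[0,T]$. With
$y=\lambda(x-z(t))$ we have, for $0\le t\le T$,
\begin{gather}
\tilde u(t,x)=u(t,x)+\lambda^{-1}\bigl(g_{A(t)}(y)+E(t,y)\bigr),\qquad
\|E(t)\|_{W^{2,r}}\le C\gamma^2,\label{ins1}\\
|\tilde z(t)-z(t)|\le C\gamma/\lambda,\qquad|\tilde S(t)-S(t)-Dg_{A(t)}(0)|\le C\gamma^2.\label{ins2}
\end{gather}
\end{lem}

\begin{proof}
We take $\gamma_0\le1$. Implied constants depend only on $K$ unless indicated. On the part of $[0,T]$ where
$\tilde u$ exists, write $\tilde u=u+\lambda^{-1}v(t,y)$, and put
\begin{align*}
U(t,y)=\lambda\bigl(u(t,z(t)+y/\lambda)-u(t,z(t))\bigr).
\end{align*}
Then $U(t,0)=0$, $DU(t,0)=S(t)$, $|DU|\le K$, and $|D^2U|+|D^3U|\le C_u/\lambda\le1$ for large $\lambda$.
Writing $\equiv$ for equality up to a gradient, we have
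\begin{align}\label{veq}
\partial_tv+(U+v)\cdot\nabla v+v\cdot\nabla U\equiv0,\qquad v(0)=g.
\end{align}

Let $V(t)=g_{A(t)}$. The operator $\partial_t+(Sy)\cdot\nabla+S^T$ annihilates $A^{-T}g(A^{-1}y)$, and it
maps a gradient $\nabla f$ to the gradient $\nabla(\partial_tf+Sy\cdot\nabla f)$. Moreover $S^T=S$, because
$\omega(t,z(t))=0$. Hence
\begin{align}\label{Veq}
\partial_tV+(Sy)\cdot\nabla V+V\cdot\nabla(Sy)\equiv0,\qquad V(0)=g.
\end{align}
Since $|A^{\pm1}|\le e^{KT}$, (F2) gives $\|V\|_{W^{3,r}}\lesssim\gamma$. Since $V$ is the projection of a
smooth compactly supported field, $|D^jV|\lesssim_{g,j}(1+|y|)^{-d-j}$. Consider
\begin{align*}
R=(U-Sy)\cdot\nabla V+V\cdot\nabla(U-Sy).
\end{align*}
By Taylor's formula $|U-Sy|\lesssim_u|y|^2/\lambda$ and $|DU-S|\lesssim_u|y|/\lambda$. Therefore
$|D^jR|\lesssim_{u,g}\lambda^{-1}(1+|y|)^{1-d}$ for $j\le2$. The last function is in $L^r$, so
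$\|R\|_{W^{2,r}}\le\gamma^2$ for large $\lambda$.

Subtracting \eqref{Veq} from \eqref{veq}, we find that $E=v-V$ satisfies $E(0)=0$ and
\begin{align*}
\partial_tE+(U+v)\cdot\nabla E+G\equiv0,\qquad G=E\cdot\nabla(U+V)+V\cdot\nabla V+R.
\end{align*}
All terms on the left are in $L^2$, so the gradient is found by applying $\QQ$. The fields
$(U+V)\cdot\nabla E$ and $E\cdot\nabla(U+V)$ have the same divergence. Thus
\begin{align*}
\partial_tE+(U+v)\cdot\nabla E=-\PP G+\QQ\bigl(E\cdot\nabla(U+V)\bigr)+\QQ(E\cdot\nabla E).
\end{align*}
Put $\mathcal E(t)=\|E(t)\|_{W^{2,r}}$. By (F2), the first two terms on the right are
$O(\mathcal E+\gamma^2)$ in $W^{2,r}$. The third is $O(\mathcal E^2)$ in $W^{2,r}$, because its gradient is
$D^2\Delta^{-1}\operatorname{tr}((DE)^2)$. The commutator of $(U+v)\cdot\nabla$ with at most two derivatives,
applied to $E$, has $L^r$ norm
\begin{align*}
\lesssim(\|DU\|_{W^{1,\infty}}+\|v\|_{W^{2,r}})\,\mathcal E\lesssim(1+\mathcal E)\mathcal E.
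\end{align*}
As $U+v$ is divergence-free, we obtain
$\mathcal E(t)\lesssim\int_0^t(\mathcal E+\mathcal E^2+\gamma^2)\,dt'$. For small $\gamma_0$, Gronwall's
inequality and continuity give $\mathcal E\lesssim\gamma^2$. In particular $D\tilde u$ stays bounded, so
$\tilde u$ exists on $[0,T]$ by (F1). This proves \eqref{ins1}.

Finally, $Y=\lambda(\tilde z-z)$ solves $Y'=(U+v)(t,Y)$ with $Y(0)=0$. Hence $|Y|\lesssim\gamma$. Since
$\|D^2V\|_\infty\lesssim\gamma$ and $\|DE\|_\infty\lesssim\gamma^2$,
\begin{align*}
\tilde S=(DU+DV+DE)(t,Y)=S+DV(t,0)+O(C_u\gamma/\lambda)+O(\gamma^2).
\end{align*}
This gives \eqref{ins2} for large $\lambda$.
\end{proof}

We shall insert two plane waves whose vorticities cancel at the origin, so that the lemma can be applied
again at the same point. Their effect on $S$ is described by the matrix
\begin{align}\label{F}
F(A)=-(\Pi_\beta\alpha)\otimes\beta-(\Pi_\alpha\beta)\otimes\alpha.
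\end{align}

\begin{lem}[The wave pair]\label{pair}
Let $g=\nabla^\perp\psi$, where $\psi(y)=\chi(y/L)(\cos y_1-\cos y_2)$. Then $\curl g(0)=0$, and
$Dg_A(0)\to F(A)$ as $L\to\infty$, uniformly on compact sets of invertible matrices.
\end{lem}
\begin{proof}
Near the origin $g=-e_1\sin y_2-e_2\sin y_1$, so $Dg(0)$ is symmetric. Put
$\Gamma(\xi)=\Pi_k(A^{-T}\xi^\perp)\otimes k$ with $k=A^{-T}\xi$. This function is even in $\xi$, continuous
in $(A,\xi)$, and $O(|\xi|^2)$. On a wave $e^{ik\cdot y}$ the operator $\PP$ acts as $\Pi_k$. Fourier
inversion therefore gives
\begin{align*}
Dg_A(0)=-\int\Gamma(\xi)\hat\psi(\xi)\frac{d\xi}{(2\pi)^d}
=\frac12\sum_\pm\int\bigl(\Gamma(\pm e_2+\xi/L)-\Gamma(\pm e_1+\xi/L)\bigr)\hat\chi(\xi)\frac{d\xi}{(2\pi)^d}.
\end{align*}
Since $\hat\chi$ decays rapidly and $\chi(0)=1$, this tends to $\Gamma(e_2)-\Gamma(e_1)=F(A)$, locally
uniformly in $A$.
\end{proof}

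For $S$ in the Banach space $\mathcal Y=C([0,T];\R^{d\times d})$, let $A[S]$ be the solution of
$\partial_tA=SA$, $A(0)=I$, and put $\cF(S)(t)=F(A[S](t))$. The map $S\mapsto A[S]$ is smooth. On a bounded
subset of $\mathcal Y$ it is Lipschitz, and the matrices $A[S](t)$ stay in a compact set of invertible
matrices. Hence $\cF:\mathcal Y\to\mathcal Y$ is bounded and Lipschitz on bounded sets.

\begin{lem}[The equation in the scale variable]\label{ode}
For every $S^0\in\mathcal Y$, the solution of $\partial_\sigma S^\sigma=\cF(S^\sigma)$ starting at $S^0$
exists for all $\sigma\ge0$. There is $c=c(S^0)>0$ such that the vectors associated with $A[S^\sigma](t)$
satisfy
\begin{align}\label{model}
\alpha^\sigma\wedge\beta^\sigma=\alpha^0\wedge\beta^0,\qquad
|\alpha^\sigma+\beta^\sigma|\ge c(\sigma t)^{1/3}\qquad(\sigma\ge0,\ 0\le t\le T).
\end{align}
\end{lem}
\begin{proof}
We drop the superscript $\sigma$. Both $\alpha$ and $\beta$ are annihilated by $\partial_t+S^T$.
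Differentiating in $\sigma$ and using \eqref{F}, we get
\begin{align*}
(\partial_t+S^T)\partial_\sigma\alpha=-F^T\alpha=|\Pi_\beta\alpha|^2\beta,\qquad
(\partial_t+S^T)\partial_\sigma\beta=-F^T\beta=|\Pi_\alpha\beta|^2\alpha.
\end{align*}
Both $\sigma$-derivatives vanish at $t=0$. Consequently
\begin{align}\label{positive}
\partial_\sigma\alpha=\mu\beta,\quad\partial_\sigma\beta=\nu\alpha,\qquad\text{where}\quad
\mu=\int_0^t|\Pi_\beta\alpha|^2dt',\quad\nu=\int_0^t|\Pi_\alpha\beta|^2dt'.
\end{align}
It follows that $\alpha\wedge\beta$ is independent of $\sigma$. Since $|F|\le2|\alpha\wedge\beta|$, the
solution is global.

By \eqref{positive}, $\alpha=b_{11}\alpha^0+b_{12}\beta^0$ and $\beta=b_{21}\alpha^0+b_{22}\beta^0$, where
the matrix $\mathsf B=(b_{ij}(\sigma,t))$ solves
\begin{align*}
\partial_\sigma\mathsf B=\begin{pmatrix}0&\mu\\\nu&0\end{pmatrix}\mathsf B,\qquad\mathsf B|_{\sigma=0}=I.
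\end{align*}
The coefficients $\mu,\nu$ are nonnegative and nondecreasing in $t$. The Picard series then shows that the
$b_{ij}$ are nonnegative and nondecreasing in both $\sigma$ and $t$, and that $b_{22}\ge1$. Let
$b=\sum b_{ij}$. The vectors $\alpha^0,\beta^0$ are linearly independent, uniformly on $[0,T]$. So, with
constants depending on $S^0$,
\begin{align*}
|\alpha+\beta|\gtrsim b,\qquad|\beta|\lesssim b,\qquad
|\Pi_\beta\alpha|=|\alpha\wedge\beta|/|\beta|\gtrsim1/b.
\end{align*}
Using $\partial_\sigma b_{12}=\mu b_{22}\ge\mu$ and the monotonicity of $b$, we conclude that
\begin{align*}
b(\sigma,t)\ge b_{12}(\sigma,t)\gtrsim\int_0^\sigma\!\!\int_0^t\frac{dt'\,d\sigma'}{b(\sigma',t')^2}
\ge\frac{\sigma t}{b(\sigma,t)^2}.
\end{align*}
Thus $|\alpha+\beta|\gtrsim b\gtrsim(\sigma t)^{1/3}$.
\end{proof}

Next we follow this curve with exact solutions of \eqref{euler}.

\begin{prop}[Large deformation]\label{deform}
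Let $u$ be a regular solution, let $\omega(0,a)=0$, and put $c_0=\frac12\min_{[0,T]}|\alpha\wedge\beta|$.
For all $\eps,M>0$ and $0<\tau\le T$ there is an $\eps$-perturbation $\tilde u$ of $u$ at $a$ such that
$\tilde\omega(0,a)=0$ and
\begin{align}\label{large}
|\tilde\alpha+\tilde\beta|>M,\qquad|\tilde\alpha\wedge\tilde\beta|>c_0\qquad\text{on }[\tau,T].
\end{align}
\end{prop}
\begin{proof}
\texttt{Step 1}. Choice of parameters.
Let $S^\sigma$ be the curve of Lemma \ref{ode} with $S^0=S$. Fix $\sigma$ with $c(\sigma\tau)^{1/3}>M$. By
\eqref{model} there is $\theta\in(0,1)$ such that \eqref{large} holds whenever
$\|\tilde S-S^\sigma\|_{\mathcal Y}\le\theta$.

Let $\mathcal N\subset\mathcal Y$ be the set of points within distance $1$ of the arc
$\{S^{\sigma'}:0\le\sigma'\le\sigma\}$. Let $\Lambda$ be a Lipschitz constant of $\cF$ on $\mathcal N$, and
let $\mathcal A$ be a compact set of invertible matrices containing $A[S'](t)$ for all $S'\in\mathcal N$ and
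$t\in[0,T]$. Put $\kappa=\theta/(2\sigma e^{\Lambda\sigma})$. Fix $g$ as in Lemma \ref{pair}, with
$|Dg_A(0)-F(A)|\le\kappa$ on $\mathcal A$, and set
\begin{align*}
C_1=\sup_{A\in\mathcal A}\|Dg_A\|_\infty,\qquad K=\|Du\|_\infty+\sigma C_1+1.
\end{align*}
Finally let $N$ be a large integer and $\delta=\sigma/N$. The constants $C$ below may depend on everything
chosen before $N$. They do not depend on $N$, $k$ or the $\lambda_k$.

\texttt{Step 2}. Iteration.
Let $u_0=u$. For $0\le k<N$, obtain $u_{k+1}$ from $u_k$ by Lemma \ref{insert}, with profile $\delta g$ and
a sufficiently large scale $\lambda_k\ge N^2$. We take the $\lambda_k$ to be distinct powers of $2$. Since
$\curl g(0)=0$, the condition $\omega_k(0,a)=0$ persists. We claim that, for large $N$,
\begin{align}\label{induct}
\|Du_k\|_\infty\le K,\qquad d_k:=\|S_k-S^{k\delta}\|_{\mathcal Y}\le\theta\qquad(0\le k\le N).
\end{align}
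Suppose this holds up to the index $k<N$. Then Lemma \ref{insert} applies to $u_k$, and
$S_k\in\mathcal N$. By \eqref{ins1}, \eqref{ins2} and
$S^{(k+1)\delta}=S^{k\delta}+\delta\cF(S^{k\delta})+O(\delta^2)$,
\begin{align*}
\|Du_{k+1}\|_\infty\le\|Du_k\|_\infty+C_1\delta+C\delta^2,\qquad
d_{k+1}\le(1+\Lambda\delta)d_k+\kappa\delta+C\delta^2.
\end{align*}
The same inequalities hold for the earlier indices, and $d_0=0$. Therefore
\begin{align*}
\|Du_{k+1}\|_\infty\le\|Du\|_\infty+\sigma(C_1+C\delta),\qquad
d_{k+1}\le\sigma e^{\Lambda\sigma}(\kappa+C\delta).
\end{align*}
For small $\delta$ this proves \eqref{induct}. In particular $\tilde u=u_N$ satisfies \eqref{large}.

\texttt{Step 3}. Size of the perturbation.
The field $\tilde u(0)-u(0)=\delta\sum_k\lambda_k^{-1}g(\lambda_k(\cdot-a))$ is supported in $B(a,C/N^2)$.
By \eqref{upper} its $B^{s+1}_{p,q}$ norm is at most $CN^{1/q-1}$. Its $L^2$ norm is at most $C\delta$, and
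by (F1) a bound of this form persists on $[0,T]$. By \eqref{ins2} and $\lambda_k\ge N^2$, we have
$|z_k-z|\le C\delta$ for every $k$.

It remains to bound $m_k=\|\omega_k-\omega\|_\infty$. By \eqref{gA} and \eqref{ins1},
$\omega_{k+1}-\omega_k$ is $O(\delta)$ on a ball $B(z_k(t),C/\lambda_k)$ and $O(\delta^2)$ outside it. On
this ball $|\omega_k|\le\delta$ if $\lambda_k$ is large, because $\omega_k(t,z_k(t))=0$. Also
$|\omega|\le C\delta$ there, because $\omega(t,z(t))=0$ and the ball lies within $C\delta$ of $z(t)$. Hence
\begin{align*}
m_{k+1}\le\max\{m_k,C\delta\}+C\delta^2,\qquad\text{and so}\qquad m_N\le C\delta+C\sigma\delta.
\end{align*}
Since $q>1$, all these bounds tend to zero as $N\to\infty$.
\end{proof}

\section{Critical norm inflation from large deformation}
A wave with initial wave vector $e_1+e_2$ and vorticity proportional to $e_1\wedge e_2$ has, at time $t$,
wave vector $\alpha+\beta$ and vorticity proportional to $\alpha\wedge\beta$. These are the two quantities
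in \eqref{large}.

\begin{prop}[Norm inflation]\label{inflate}
Let $u$ be a regular solution with $\omega(0,a)=0$, and let $\eps,M>0$ and $0<\tau\le T$. There are an
$\eps$-perturbation $\tilde u$ of $u$ at $a$ and a continuous map $h:[\tau,T]\to B(0,\eps)\setminus\{0\}$
such that
\begin{align}\label{infl}
\|\Delta^d_{h(t)}\tilde\omega(t)\|_{L^p(B(z(t),\eps))}>M|h(t)|^s\qquad(\tau\le t\le T).
\end{align}
\end{prop}
\begin{proof}
For $L\ge1$ let
\begin{align*}
g=\eta L^{-s}\,\nabla^\perp\bigl(\chi(y/L)\sin(y_1+y_2)\bigr).
\end{align*}
Then $\|g\|_{W^{d+1,p}}\lesssim\eta$ and $\gamma=\|g\|_{W^{3,r}}\lesssim\eta L^{d/r-s}$. Note that $d/r<s$.
By \eqref{upper} we can fix $\eta=\eta(\eps)>0$ so that
$\|\lambda^{-1}g(\lambda\,\cdot)\|_{B^{s+1}_{p,q}}<\eps/4$ for all $L\ge 1$ and all dyadic $\lambda\ge1$. Let
\begin{align*}
c_1=\inf_{L\ge1}\|\chi(x)\sin(L(x_1+x_2))\|_p>0,
\end{align*}
let $c_0$ be as in Proposition \ref{deform}, and fix $M_1\ge\pi$ with $c_0c_1\eta(M_1/\pi)^s>M$.

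Let $u_1$ be the $\eps/2$-perturbation given by Proposition \ref{deform} with $M_1$ in place of $M$. Insert
$g$ into $u_1$ by Lemma \ref{insert}, with $K=1+\|Du_1\|_\infty$, and call the result $\tilde u$. Here we
take first $L$ and then the dyadic number $\lambda$ sufficiently large. Implied constants below may depend
on $u_1$ and $\eta$, but not on $L$, $\lambda$ or $t$. By \eqref{ins1},
$\|\tilde\omega-\omega_1\|_\infty\lesssim\gamma$, which tends to zero as $L\to\infty$. Together with
\eqref{ins2} and (F1), this shows that $\tilde u$ is an $\eps/2$-perturbation of $u_1$ at $a$.

Fix $t\in[\tau,T]$ and put $k=\alpha_1+\beta_1$. We compare
\begin{align*}
\Omega(y)=\tilde\omega(t,z_1(t)+y/\lambda)\quad\text{with}\quad
H(y)=2\eta L^{-s}\chi(A_1^{-1}y/L)\sin(k\cdot y)\,\alpha_1\wedge\beta_1.
\end{align*}
By \eqref{gA}, $\curl g_{A_1}=H+O(L^{-s-1})$. Let $\rho=d+2\max_{[0,T]}|A_1|$. On $B(0,2\rho L)$ we have
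$\omega_1(t,z_1(t)+y/\lambda)=O(L/\lambda)$, since $\omega_1(t,z_1(t))=0$. So \eqref{ins1} and H\"older's
inequality give
\begin{align}\label{err}
\|\Omega-H\|_{L^p(B(0,2\rho L))}\lesssim L^{s+1}\lambda^{-1}+L^{-1}+L^{s-d/r}\gamma^2.
\end{align}
The last term is $O(L^{d/r-s})$, so the right side is as small as we wish.

Let $h_0=\pi k/|k|^2$, which is half a wavelength. By \eqref{large}, $|h_0|<\pi/M_1\le1$. Translation by
$h_0$ reverses the sign of $\sin(k\cdot y)$ and changes the cutoff by $O(1/L)$. Hence
$\Delta^d_{h_0}H=(-2)^dH+O(L^{-s-1})$. Moreover $H$ is supported in $B(0,\rho L)$, and
$\|H\|_p\ge2c_0c_1\eta$ by \eqref{large} and $\det A_1=1$. With \eqref{err} we obtain
\begin{align*}
\|\Delta^d_{h_0}\Omega\|_{L^p(B(0,\rho L))}\ge c_0c_1\eta>M|h_0|^s.
\end{align*}
Now put $h(t)=h_0/\lambda$ and return to the variable $x$. Both sides are multiplied by $\lambda^{-s}$. For
large $\lambda$ we have $|h(t)|<\eps$ and $B(z_1(t),\rho L/\lambda)\subset B(z(t),\eps)$, and \eqref{infl}
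follows.
\end{proof}

\section{From local to global: proof of Theorem \ref{main}}
Decreasing $q$ if necessary, we assume $1<q\le\min\{p,2\}$. By (F4) the Besov norm in (1) then controls the
Sobolev norm.

\texttt{Step 1}. The sequence of perturbations.
Choose pairwise disjoint balls $B(a_n,4\rho_n)$, $n\ge1$, of finite total volume and disjoint from
$\supp\bar\omega(0)$. In the non-compact case let $|a_n|\to\infty$. In the compact case place them in a
compact subset of the prescribed ball, with $a_n$ tending to its center $a_*$. Choose $\tau_n\in(0,T]$
tending to $0$.

Let $u^0=\bar u$. Obtain $u^n$ from $u^{n-1}$ by Proposition \ref{inflate} with
$(a,\eps,M,\tau)=(a_n,\eps_n,2n,\tau_n)$, where $\eps_n\le\rho_n/(d+1)$ and $\eps_1\le\frac12$. This is
possible because $\omega^{n-1}(0)$ vanishes near $a_n$. Denote by $h_n(t)$ and $B_n(t)$ the vector and the
ball in \eqref{infl}. Since $\min|h_n|>0$, there is $\kappa_n>0$ such that
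\begin{align}\label{persist}
\|f-\omega^n\|_\infty\le\kappa_n\quad\Longrightarrow\quad
\|\Delta^d_{h_n(t)}f(t)\|_{L^p(B_n(t))}\ge n|h_n(t)|^s\quad(\tau_n\le t\le T)
\end{align}
for every continuous $f$. We require $\eps_{n+1}\le\frac12\min\{\eps_n,\kappa_n\}$, so that
$\sum_{j>n}\eps_j\le\min\{\eps_n,\kappa_n\}$.

\texttt{Step 2}. The limit.
The $\omega^n$ converge uniformly, and the $u^n$ converge in $C([0,T];L^2)$. The support of $\omega^n(t)$
has measure at most $|\supp\bar\omega(0)|+\sum_j|B(a_j,\rho_j)|$. Hence the $\omega^n$ also converge in
$C([0,T];L^1)$. By (F3) the $u^n$ converge uniformly and are uniformly log-Lipschitz, so they converge in
$C([0,T];C^\theta)$ for $\theta<1$. The limit $u$ solves \eqref{euler} and has the regularity stated in (2).
The norms of $w=u(0)-\bar u(0)$ listed in (1) are $O(\eps_1)$, which proves (1) for small $\eps_1$.

Since $\|\omega-\omega^n\|_\infty\le\kappa_n$, \eqref{persist} and \eqref{lower} give
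$\|\omega(t)\|_{\dot B^s_{p,\infty}}\gtrsim n$ whenever $\tau_n\le t$. Letting $n\to\infty$ and using (F4),
we obtain (3).

Uniqueness follows from Yudovich's argument \cite{Yu}. A second solution $u'$ with finite energy and bounded
vorticity is bounded. By the energy estimate and (F3), $Z=\|u'-u\|_2^2$ satisfies
\begin{align*}
Z'\le2\|Du\|_\ell\|u'-u\|^2_{2\ell/(\ell-1)}\le C\ell Z^{1-1/\ell}\qquad(2\le\ell<\infty).
\end{align*}
Thus $Z(t)\le(Ct)^\ell$. Letting $\ell\to\infty$ gives $Z=0$ for $t<1/C$, and we iterate in time.

\texttt{Step 3}. Smoothness.
Fix $j$ and let $G_j=\bigcup_{i>j}B(a_i,\rho_i)$. This set has positive distance from $\supp\omega^j(0)$. For
$n>j$, let $\zeta(t)$ be the part of $\omega^n(t)$ that the flow $\phi^n$ carries from $\supp\omega^j(0)$.
The rest of $\omega^n(t)$ is supported in $\phi^n(t,G_j)$.

By the uniform log-Lipschitz bound, the maps $\phi^n(t,\cdot)$ and their inverses have a common modulus of
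continuity. So the two parts stay a positive distance apart, uniformly in $n$ and $t$. The kernel of $\cK$ is
smooth away from the origin, and therefore every derivative of $u^n-\cK\zeta=\cK(\omega^n-\zeta)$ is bounded
on $\supp\zeta$, uniformly in $n$ and $t$. Now $\zeta$ solves \eqref{vort} with velocity $u^n$. For an integer
$m>d/2$, the usual $H^m$ energy estimate and (F3) give
\begin{align*}
\frac d{dt}\|\zeta\|_{H^m}\lesssim_{j,m}\bigl(1+\|\zeta(t)\|_\infty+\|D\cK\zeta(t)\|_\infty\bigr)\|\zeta\|_{H^m}
\lesssim_{j,m}\|\zeta\|_{H^m}\log(e+\|\zeta\|_{H^m}).
\end{align*}
As $\zeta(0)=\omega^j(0)$, all the norms $\|\zeta(t)\|_{H^m}$ are bounded independently of $n$ and $t$.

In the non-compact case, let $Q$ be any compact subset of $[0,T]\times\R^d$. The velocities are uniformly
bounded, so for large $j$ no trajectory of $u^n$ starting in $G_j$ meets $Q$. In the compact case, the flows
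$\phi^n$ converge uniformly to the flow $\phi$ of $u$, by Osgood's lemma. Put $x_*(t)=\phi(t,a_*)$, and let
$Q$ be any compact set that avoids the graph of $x_*$. The sets $G_j$ shrink to $a_*$, so the same conclusion
holds for large $j$ and $n>j$.

In both cases $\omega^n=\zeta$ on $Q$. Hence all spatial derivatives of $\omega$ are locally bounded, and by
interpolation continuous, in the region concerned. Since $\Delta u=\dv\omega$ and
$-\Delta\mathsf p=\operatorname{tr}((Du)^2)$, interior elliptic regularity gives the same for $u$ and
$\mathsf p$, and then \eqref{euler} gives it for $\partial_tu$. This proves (4a) and (4b). \qed

\begin{rem}[Localized form of (3)]\label{local}
The compact-case theorems of \cite{BL} also locate the growth in isolated smooth patches. This can be read
off from the construction. By (F3), $\|u^n\|_\infty\le U_*$ for a constant $U_*$ that does not depend on the
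choice of the $\tau_n$ and $\eps_n$. Take $2\tau_n<\min\{T,1/n,\rho_n/(2U_*)\}$, and put
$\Omega_n^1=B(a_n,2\rho_n)$ and $\Omega_n^2=B(a_n,3\rho_n)$.

For $t\le2\tau_n$ no particle has moved farther than $\rho_n/2$. So $\omega(t)$ vanishes on
$\Omega_n^2\setminus\Omega_n^1$, and by Step 3 the patch $\omega_n(t)=\omega(t)\mathbf 1_{\Omega_n^1}$ belongs
to $C_c^\infty(\Omega_n^1)$. The inequality in \eqref{persist} involves only points of $\Omega_n^1$, and
$\omega^{n-1}(t)$ vanishes there. Hence
\begin{align*}
\|\omega_n(t)\|_{\dot B^s_{p,\infty}}\gtrsim n\quad(\tau_n\le t\le2\tau_n),\qquad
\|\omega_n(t)\|_\infty\le2\eps_n\quad(0\le t\le2\tau_n).
\end{align*}
For $p=2$ the first bound gives $\|\omega_n(t)\|_{\dot H^{d/2}}\gtrsim n$.

The tail estimates stated in \cite{BL} follow on taking $\eps_n$ small in terms of $\rho_n$. Indeed,
$\||\nabla|^3\omega_n\|_{L^2(\R^d\setminus\Omega_n^2)}\le C(\rho_n)\eps_n$. Next, choose a dyadic $J$ with
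$J^s\|P_J\omega_n(\tau_n)\|_p\gtrsim n$. By continuity this bound persists on a short time interval, and it
forces $J^s\gtrsim1/\eps_n$. The norms $\|P_J\omega_n\|_{L^p(\R^d\setminus\Omega_n^2)}$ and
$\|P_J(\omega-\omega_n)\|_{L^p(\Omega_n^2)}$ are $O_m((J\rho_n)^{-m})$ for every $m$, so their sum is at most
$J^{-100}$. Passing to a subsequence removes the implied constants in the lower bounds.
\end{rem}

\end{document}
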